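\documentclass[british,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{babel,amssymb,mathtools,amsthm,enumitem}
\usepackage[a4paper,margin=1.25in]{geometry}
\usepackage{hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\ld}{\underline{\dim}}
\newcommand{\ud}{\overline{\dim}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Exact dimensionality below H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Barreira, Pesin and Schmeling proved the Eckmann--Ruelle conjecture, that hyperbolic ergodic measures are exact dimensional, for diffeomorphisms whose derivative is H\"older continuous. We show that no weaker modulus of continuity suffices: if $\omega$ is not H\"older, then every closed manifold of dimension at least two has a $C^{1,\omega}$ diffeomorphism for which the conclusion fails. In the class $C^1$ it fails even under uniform hyperbolicity. We construct two strongly separated $C^1$ contractions of the plane whose stationary measure is not exact dimensional, which answers a question of Baker, Banaji, Feng, Lai and Xiong, and obtain similar examples for expanding maps and horseshoes. Both constructions control the measure on windows of scales $[\Phi(\delta),\delta]$, as in Banaji's generalised intermediate dimensions.
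\end{abstract}

\tableofcontents

\section{Introduction}

A measure $\mu$ is \emph{exact dimensional} if $\log\mu(B(x,r))/\log r$ converges to the same constant as $r\to0^+$ at almost every point $x$. The Hausdorff, packing and entropy dimensions of such a measure all agree. The Eckmann--Ruelle conjecture~\cite{ER} predicted this property for ergodic measures of smooth systems with no zero Lyapunov exponent. Young~\cite{Young} had established it on surfaces, and Barreira, Pesin and Schmeling~\cite{BPS}, building on~\cite{LY}, proved it for $C^{1+\alpha}$ diffeomorphisms in every dimension. It also holds for $C^2$ expanding maps~\cite{QX}, and for the stationary measures of iterated function systems (IFSs) which are affine~\cite{BK,Feng} or $C^1$ and conformal~\cite{FH}.

The last result suggests that a continuous derivative might be enough in general. The counterexamples known to us give up either hyperbolicity or differentiability. Ledrappier and Misiurewicz~\cite{LM} found interval maps for which the exponent is zero, and Pesin and Weiss~\cite{PW} found a H\"older homeomorphism. The closest earlier result is due to Baker, Banaji, Feng, Lai and Xiong~\cite{BBFLX}, who constructed a bi-Lipschitz IFS with a stationary measure that is not exact dimensional. Their maps are not differentiable at any point of the attractor, and they record the case of differentiable contractions as open. Self-affine sets with no box dimension have recently been found~\cite{SA}, but their stationary measures are exact dimensional by~\cite{Feng}. Pugh~\cite{Pugh} and Bonatti, Crovisier and Shinohara~\cite{BCS} showed that Pesin's stable manifold theorem fails in the class $C^1$. This rules out the method of~\cite{BPS} in that class, but does not decide whether the conclusion survives. Here we show that it does not, and determine exactly how regular the derivative has to be.

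We use the language of dimension interpolation. The intermediate dimensions of~\cite{FFK} examine a set through the windows of scales $[\delta^{1/\theta},\delta]$. Banaji~\cite{Banaji} allowed general windows $[\Phi(\delta),\delta]$, which may be longer than any power. He showed that windows chosen to suit a compact set already detect its Hausdorff dimension~\cite[Theorem~6.1]{Banaji}, and used alternating windows to build sets whose upper and lower dimensions differ~\cite[Section~5.4]{Banaji}. We state our estimates for invariant measures on such windows. An estimate which is confined to a window, however long, survives every sufficiently small displacement of the measure. We may therefore change the derivative at scales below the window, force a different estimate on a later window, and repeat. The length of the windows also governs regularity: a change of size $\delta$ in the derivative which reaches down to scale $\delta^{1/\theta}$ is $\theta$-H\"older, so a modulus which is not H\"older leaves room for every $\theta>0$.

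\subsection{Summary and discussion of results}

Section~\ref{s:prelim} fixes the terminology and states the results that we quote. Section~\ref{s:windows} contains two simple lemmas about windows of scales.

Section~\ref{s:ifs} concerns uniformly contracting or hyperbolic systems. For any $0<s<t<1$, Theorem~\ref{t:ifs} gives two strongly separated $C^1$ contractions of $\R^2$ whose stationary measure has lower local dimension at most $s$ and upper local dimension $t$ almost everywhere. Each behaviour lasts throughout windows of any prescribed length. This answers the question from~\cite{BBFLX}, in the smallest dimension in which $C^1$ examples can exist. Corollary~\ref{c:horseshoe} deduces that exact dimensionality fails for a Bernoulli measure of a $C^1$ expanding map of the $2$-torus, and for the measure of maximal entropy of a $C^1$ horseshoe in each dimension $d\ge3$.

Section~\ref{s:sharp} contains the main result, Theorem~\ref{t:sharp}. On any closed manifold of dimension at least two, the Eckmann--Ruelle conjecture holds for $C^{1,\omega}$ diffeomorphisms \emph{if and only if} the modulus $\omega$ is H\"older. The examples on surfaces can be taken to preserve area. They have zero entropy, and we do not know whether there are surface diffeomorphisms giving examples of positive entropy.

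\section{Preliminaries and definitions}\label{s:prelim}

Balls are closed, and matrices carry the operator norm. The \emph{lower} and \emph{upper local dimensions} of a Borel probability measure $\mu$ at $x$ are
\[ \ld(\mu,x)\coloneqq\liminf_{r\to0^+}\frac{\log\mu(B(x,r))}{\log r};\qquad \ud(\mu,x)\coloneqq\limsup_{r\to0^+}\frac{\log\mu(B(x,r))}{\log r}. \]
A compactly supported ergodic measure $\mu$ of a $C^1$ diffeomorphism $f$ is \emph{hyperbolic} if none of its Lyapunov exponents is zero. The largest exponent is
\begin{equation}\label{e:exponent}
\chi(f,\mu)=\inf_{n\ge1}\frac1n\int\log\|Df^n\|\,d\mu.
\end{equation}

\begin{defn}
A \emph{modulus} is a continuous, concave, increasing function $\omega\colon[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$. It is \emph{H\"older} if $\omega(r)=O(r^\alpha)$ as $r\to0^+$ for some $\alpha>0$. We write
\[ \|u\|_{1,\omega}\coloneqq\|u\|_{C^1}+\sup_{x\ne y}\frac{\|Du(x)-Du(y)\|}{\omega(|x-y|)}, \]
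and call a map $C^{1,\omega}$ if this norm is locally finite in smooth charts.
\end{defn}

\begin{thm}[\cite{BPS}]\label{t:bps}
If $\alpha>0$, then every hyperbolic ergodic measure of a $C^{1+\alpha}$ diffeomorphism of a closed manifold is exact dimensional.
\end{thm}

We also use the \emph{disc theorem}~\cite[Chapter~8, Section~3]{Hirsch} in the following form. If $d\ge2$ and $V\subset\R^d$ is a compact convex set, or a disjoint union of two such sets, then every orientation-preserving $C^\infty$ embedding of a neighbourhood of $V$ into $\R^d$ agrees near $V$ with a compactly supported $C^\infty$ diffeomorphism of $\R^d$.

Throughout, $\Phi$ is \emph{admissible} in the sense of~\cite{Banaji}: it is a monotonic function with $0<\Phi(\delta)\le\delta$ for small $\delta>0$, and $\Phi(\delta)/\delta\to0$ as $\delta\to0^+$.

\section{Windows of scales}\label{s:windows}

Our measures will be images of a fixed probability space $(\Omega,\PP)$ under measurable maps $\pi\colon\Omega\to\R^2$. Two such maps are \emph{$\rho$-close} if $\PP(|\pi-\pi'|>\rho)\le\rho$.

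\begin{defn}
Let $\mu=\pi_*\PP$, let $I\subset(0,1)$ be a compact interval, and let $s,\eta\in(0,1)$. We say that $\pi$ is \emph{$(s,\eta)$-heavy}, respectively \emph{$(s,\eta)$-light}, on $I$ if for all $x$ in a set of $\mu$-measure greater than $1-\eta$ and all $r\in I$,
\[ \mu(B(x,r))\ge r^s,\qquad\text{respectively}\qquad\mu(B(x,r))\le r^s. \]
We add the word \emph{strongly} if these inequalities can be replaced by
\[ \mu(B(x,r/2))\ge2r^s,\qquad\text{respectively}\qquad\mu(B(x,2r))\le r^s/2. \]
\end{defn}

Local dimensions can change under arbitrarily small displacements, but the estimates that they give on a single window are stable.

\begin{lemma}\label{l:window}
Let $\mu=\pi_*\PP$ and $s,\eta\in(0,1)$.
\begin{enumerate}[label=(\roman*)]
\item If $\ud(\mu,x)<s$ almost everywhere, then $\pi$ is strongly $(s,\eta)$-heavy on $[\Phi(\delta),\delta]$ for all small $\delta$. If $\ld(\mu,x)>s$ almost everywhere, then the same holds with `light' in place of `heavy'.
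\item If $\pi$ is strongly $(s,\eta)$-heavy on $I$, then there is $\rho>0$ such that every map which is $\rho$-close to $\pi$ is $(s,\eta)$-heavy on $I$. The same holds for `light'.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At almost every $x$ the required inequality holds for all small $r$. Thus the measure of the set where it holds for all $r\le\delta$ tends to $1$ as $\delta\to0^+$.

(ii) Let $\pi'$ be $\rho$-close to $\pi$, where $\rho\le(\min I)/4$, and let $\mu'=\pi'_*\PP$. If $|\pi(w)-\pi'(w)|\le\rho$ and $r\in I$, then by the triangle inequality
\[ \mu(B(\pi(w),r/2))-\rho\le\mu'(B(\pi'(w),r))\le\mu(B(\pi(w),2r))+\rho. \]
We have $\rho\le r^s/2$, and the excluded $w$ have probability at most $\rho$. Both claims follow for small $\rho$.
\end{proof}

The next lemma says that a modulus which is not H\"older accommodates windows $[\delta^{1/\theta},\delta]$ for every $\theta$.

\begin{lemma}\label{l:cost}
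Let $\omega$ be a modulus which is not H\"older, let $\theta\in(0,1)$, and let $\delta_k\to0$ be a positive geometric sequence. Suppose that smooth maps $u_k\colon\R^2\to\R^2$ satisfy $\|u_k\|_{C^1}\le C\delta_k$ and $\|D^2u_k\|_\infty\le C\delta_k^{1-1/\theta}$. Then $\liminf_{k\to\infty}\|u_k\|_{1,\omega}=0$.
\end{lemma}

\begin{proof}
Let $r_k\coloneqq\delta_k^{1/\theta}$. Since $\omega$ is concave and increasing,
\[ \|Du_k(x)-Du_k(y)\|\le2C\delta_k\min\Big\{1,\frac{|x-y|}{r_k}\Big\}\le\frac{2Cr_k^\theta}{\omega(r_k)}\,\omega(|x-y|). \]
If $r_k^\theta/\omega(r_k)$ were bounded away from $0$, then we would have $\omega(r)=O(r^\theta)$, because $(r_k)$ is geometric and $\omega$ is increasing.
\end{proof}

\section{Iterated function systems}\label{s:ifs}

In this section a \emph{$C^1$ IFS} is a pair $F=(f_0,f_1)$ of contracting $C^1$ diffeomorphisms of $\R^2$. Let $\Sigma\coloneqq\{0,1\}^{\mathbb N}$, with shift $\sigma$ and $(1/2,1/2)$ Bernoulli measure $\PP$. The \emph{coding map} is the continuous map $\pi_F\colon\Sigma\to\R^2$ satisfying $\pi_F(\bi)=f_{i_1}(\pi_F(\sigma\bi))$ for $\bi=i_1i_2\dotsm$. The \emph{attractor} is $K_F\coloneqq\pi_F(\Sigma)$, and the \emph{stationary measure} is $\mu_F\coloneqq(\pi_F)_*\PP$. The IFS is \emph{strongly separated} if $f_0(K_F)\cap f_1(K_F)=\varnothing$.

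\begin{thm}\label{t:ifs}
Let $0<s<t<1$ and let $\Phi$ be admissible. There is a strongly separated $C^1$ IFS whose stationary measure $\mu$ satisfies
\[ \ld(\mu,x)\le s<t=\ud(\mu,x)\qquad\text{for $\mu$-almost every }x. \]
Moreover, there are $\delta_k,\delta_k'\to0$ such that for $\mu$-almost every $x$ and all large $k$,
\begin{equation}\label{e:windows}
\begin{aligned}
\mu(B(x,r))&\ge r^s&&\text{for all }r\in[\Phi(\delta_k),\delta_k],\\
\mu(B(x,r))&\le r^{tk/(k+1)}&&\text{for all }r\in[\Phi(\delta_k'),\delta_k'].
\end{aligned}
\end{equation}
\end{thm}

The example is a perturbation of an affine system. Let $a\coloneqq2^{-1/t}<1/2$, and choose $b\in(0,a)$ so small that
\begin{equation}\label{e:chibar}
\bar\chi\coloneqq-\tfrac14\log(a^3b)>\frac{\log2}{s}.
\end{equation}
Put $A_0\coloneqq\operatorname{diag}(a,a)$, $A_1\coloneqq\operatorname{diag}(a,b)$, $Q\coloneqq[0,1]^2$ and
\[ g_i(p)\coloneqq A_ip+\Big(\frac{1-2a}4+\frac i2\Big)(1,1), \]
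so that $g_0(Q)\subset(0,1/2)^2$ and $g_1(Q)\subset(1/2,1)^2$. Let $\eta_0\coloneqq\frac12\min\{b,\frac12-a\}$. Let $\mathcal U$ be the set of pairs $F$ of $C^1$ maps such that $f_i=g_i$ outside $Q$ and
\[ [F]\coloneqq\max_i\|Df_i-A_i\|_\infty\le\eta_0. \]
This set is complete in the $C^1$ metric. If $F\in\mathcal U$ then $f_i$ is a diffeomorphism, because $\eta_0<b$, and hence $f_i(Q)=g_i(Q)$. Its Lipschitz constant is at most $\lambda\coloneqq a+\eta_0<1/2$. Thus $F$ is a strongly separated $C^1$ IFS, and
\begin{equation}\label{e:coding}
\|\pi_F-\pi_{F'}\|_\infty\le2\max_i\|f_i-f_i'\|_\infty\qquad\text{for }F,F'\in\mathcal U.
\end{equation}

\subsection{Changing the derivative on the attractor}

By a \emph{cocycle} we mean a locally constant map $L$ from $\Sigma$ to the $2\times2$ matrices. An example is $A(\bi)\coloneqq A_{i_1}$. We say that $F\in\mathcal U$ \emph{carries} $L$ if, for every $\bi$, the derivative $Df_{i_1}$ equals $L(\bi)$ throughout a neighbourhood of $\pi_F(\sigma\bi)$. By compactness there are then $\rho_0>0$ and a locally constant $v\colon\Sigma\to\R^2$ such that
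\begin{equation}\label{e:affine}
f_{i_1}(p)=L(\bi)p+v(\bi)\qquad\text{for all }\bi\in\Sigma\text{ and }p\in B(\pi_F(\sigma\bi),\rho_0).
\end{equation}

The following lemma lets us change the cocycle while moving the attractor as little as we please. It is an analogue of Franks' lemma~\cite{Franks}; a related linearisation result for horseshoes appears in~\cite{ACW}.

\begin{lemma}\label{l:franks}
Suppose that $F\in\mathcal U$ carries $L$, that $[F]\le\eta_0-\epsilon$, and that $L'$ is a cocycle with $\|L'-L\|_\infty<\epsilon$. Then $F$ is a uniform limit of systems $F'\in\mathcal U$ which carry $L'$ and satisfy $\|Df_i'-Df_i\|_\infty<\epsilon$ for $i=0,1$.
\end{lemma}

\begin{proof}
The attractor has zero length, so there are uniformly small maps whose derivative is the identity near it. Using such a map as a perturbation moves the attractor, and we correct for this with a fixed point argument.

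The images under $\pi_F$ of the cylinders of any given length are disjoint compact subsets of the interior of $Q$. After reducing $\rho_0$, we can therefore choose smooth matrix-valued functions $E_0,E_1$, supported in $Q$, such that $\|E_i\|_\infty<\epsilon$ and $E_{i_1}=L'(\bi)-L(\bi)$ on $B(\pi_F(\sigma\bi),\rho_0)$ for all $\bi$. Fix a continuous $\zeta\colon\R\to[0,1]$ which equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$. Given $n$ and a family $z=(z_w)_{w\in\{0,1\}^n}$ of points of $Q$, define $\psi_z\colon\R^2\to\R^2$ by
\[ \psi_z(p)_l\coloneqq\int_{-\infty}^{p_l}\max_w\zeta\big(\lambda^{-n}(u-z_{w,l})\big)\,du,\qquad l=1,2. \]
Then $\psi_z$ is $C^1$, with $|\psi_z|\le12(2\lambda)^n$ and $\|D\psi_z\|\le1$, and $D\psi_z$ is the identity on each $B(z_w,2\lambda^n)$. Let $f_i^z\coloneqq f_i+E_i\psi_z$. For large $n$ and all $z$ we have $\|Df_i^z-Df_i\|_\infty<\epsilon$, so $F^z\in\mathcal U$. Also $F^z\to F$ uniformly as $n\to\infty$, at a rate independent of $z$.

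By~\eqref{e:coding}, $z\mapsto(\pi_{F^z}(w000\dotsm))_w$ is a continuous self-map of $Q^{2^n}$. Let $z$ be a fixed point, given by Brouwer's theorem, and put $F'\coloneqq F^z$. The image under $\pi_{F'}$ of the cylinder $[w]$ contains $z_w$ and has diameter at most $\sqrt2\lambda^n$. Hence $D\psi_z$ is the identity near $K_{F'}$. For large $n$ we also have $\|\pi_{F'}-\pi_F\|_\infty<\rho_0$. Then $E_{i_1}$ is constant near $\pi_{F'}(\sigma\bi)$, and there $Df'_{i_1}=L(\bi)+(L'(\bi)-L(\bi))$, as required.
\end{proof}

\subsection{Approximation by small and large measures}

The cocycle $A$ has two distinct Lyapunov exponents, whose average is $-\bar\chi$. Following an idea of Ma\~n\'e and Bochi~\cite{Bochi}, we bring them together by occasionally turning one axis into the other. Their theorem does not hold over one-sided shifts in general~\cite{VY}, so we give a direct argument.

\begin{lemma}\label{l:small}
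For every $\epsilon\in(0,1)$ there is a cocycle $L$ with $\|L-A\|_\infty<\epsilon$ such that, if $F\in\mathcal U$ carries $L$, then $\ud(\mu_F,x)<s$ almost everywhere.
\end{lemma}

\begin{proof}
By~\eqref{e:chibar} we can fix $\gamma>0$ with $\bar\chi-\gamma>(\log2)/s$. Let $\hat A_i\coloneqq(\det A_i)^{-1/2}A_i$. Then $\hat A_0$ is the identity and $\hat A_1=\operatorname{diag}(\kappa,\kappa^{-1})$, where $\kappa\coloneqq\sqrt{a/b}$.

We first treat one block of $n=2N$ independent, uniformly distributed letters $j_1,\dotsc,j_n$. Define matrices $C_l=C(j_1,\dotsc,j_l)\coloneqq R_l\hat A_{j_l}$ recursively. For $l\le N$, let $R_l$ be the identity. For $l>N$, consider the image of the horizontal axis under $\hat A_{j_l}C_{l-1}\dotsm C_1$. Let $R_l$ be the rotation through an angle at most $\epsilon$ which brings this line closest to the vertical, breaking ties anticlockwise. A run of $\lceil\pi/(2\epsilon)\rceil$ zeros makes the line vertical, after which it stays vertical and all the rotations are trivial.

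Let $W\coloneqq\lceil\sqrt N\rceil$. With probability tending to $1$ as $N\to\infty$, such a run occurs among $j_{N+1},\dotsc,j_{N+W}$. In that case
\[ \Pi(j_1,\dotsc,j_n)\coloneqq C_n\dotsm C_1=\hat A_1^{S'}\,\Pi_0\,\hat A_1^{S}, \]
where $S\coloneqq\sum_{l\le N}j_l$, $S'\coloneqq\sum_{l>N+W}j_l$, $\|\Pi_0\|\le\kappa^W$, and the top left entry of $\Pi_0$ is zero. The other three entries give $\|\Pi\|\le2\kappa^{W+|S-S'|}$. We always have $1\le\|\Pi\|\le\kappa^n$, and $\mathbb E|S-S'|=O(\sqrt N)$. We can therefore fix $n$ with $\mathbb E\log\|\Pi\|\le\gamma n/4$.

Next we arrange these blocks along a sequence. For large integers $M$ and $J$, let $\ell(\bi)\in[0,\infty]$ be the least $k\ge0$ such that $\sigma^k\bi$ starts with $M$ ones. If $1\le\ell(\bi)\le Jn$, put $\hat L(\bi)\coloneqq C(i_l,\dotsc,i_1)$, where $1\le l\le n$ and $l\equiv\ell(\bi)$ modulo $n$. Otherwise put $\hat L(\bi)\coloneqq\hat A_{i_1}$. Then $L(\bi)\coloneqq(\det A_{i_1})^{1/2}\hat L(\bi)$ is locally constant, and $\|L-A\|_\infty\le a\epsilon$.

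Let $G\coloneqq\{\bi:\ell(\bi)\in\{n,2n,\dotsc,Jn\}\}$. If $\bi\in G$ then $\ell(\sigma^k\bi)=\ell(\bi)-k$ for $0\le k\le n$, so
\[ \hat L(\bi)\dotsm\hat L(\sigma^{n-1}\bi)=\Pi(i_n,\dotsc,i_1). \]
The sets $\sigma^{-k}G$ with $0\le k<n$ are disjoint and cover $\{n\le\ell\le Jn\}$. By taking first $M$ and then $J$ large, we may assume that $2^{-M}\le1/n$ and $(1-n\PP(G))\log\kappa\le\gamma/2$. Now $G$ is contained in $\sigma^{-n}(G\cup\{\ell=0\})$, an event which has probability at most $2/n$ and is independent of $i_1,\dotsc,i_n$. Cut a long product into the blocks which start at visits to $G$ and the remaining single factors. By Birkhoff's theorem, almost surely
\begin{align*}
\limsup_{k\to\infty}\frac1k\log\|\hat L(\bi)\dotsm\hat L(\sigma^{k-1}\bi)\|
&\le\int_G\log\|\Pi(i_n,\dotsc,i_1)\|\,d\PP+\frac\gamma2\\
&\le\frac2n\,\mathbb E\log\|\Pi\|+\frac\gamma2\le\gamma.
\end{align*}
The mean of $\frac12\log\det A_{i_1}$ is $-\bar\chi$, so the corresponding limit for $L$ is at most $\gamma-\bar\chi$.

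Finally, let $F$ carry $L$, and choose $m$ so that $L$ and $v$ in~\eqref{e:affine} depend only on the first $m$ letters. If $\bi$ and $\bj$ agree in the first $k+m$ places, then
\[ \pi_F(\bi)-\pi_F(\bj)=L(\bi)\dotsm L(\sigma^{k-1}\bi)\big(\pi_F(\sigma^k\bi)-\pi_F(\sigma^k\bj)\big). \]
Thus the ball about $\pi_F(\bi)$ of radius $\sqrt2\|L(\bi)\dotsm L(\sigma^{k-1}\bi)\|$ has measure at least $2^{-k-m}$. It follows that $\ud(\mu_F,\pi_F(\bi))\le(\log2)/(\bar\chi-\gamma)<s$ almost surely.
\end{proof}

Let $\mathcal A$ be the set of $F\in\mathcal U$ which carry $A$ and satisfy $[F]<\eta_0$. It contains $(g_0,g_1)$. Large measures in $\mathcal A$ come from varying a translation, as in~\cite{Falconer}.

\begin{lemma}\label{l:large}
The systems $F\in\mathcal A$ with $\ld(\mu_F,x)\ge t$ almost everywhere are $C^1$ dense in $\mathcal A$.
\end{lemma}

\begin{proof}
Let $F\in\mathcal A$, and let $\beta$ be a smooth function, supported in $Q$, which equals $1$ near $g_0(Q)\cup g_1(Q)$. Put $F^u\coloneqq(f_0,f_1+(u\beta,0))$. By~\eqref{e:coding} and~\eqref{e:affine}, there is $u_0>0$ such that for $|u|\le u_0$ we have $F^u\in\mathcal A$, with $v(\bi)$ replaced by $v(\bi)+(ui_1,0)$. Hence
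\[ \pi_{F^u}(\bi)=\pi_F(\bi)+\Big(u\sum_{k\ge1}a^{k-1}i_k,\,0\Big). \]
If $\bi$ and $\bj$ first differ in place $n+1$, then the corresponding sums differ by at least $a^n(1-2a)/(1-a)$. For $0<t'<t$ it follows, since $t'<1$ and $a^{-t}=2$, that
\[ \int_{-u_0}^{u_0}\iint\frac{d\PP(\bi)\,d\PP(\bj)}{|\pi_{F^u}(\bi)-\pi_{F^u}(\bj)|^{t'}}\,du\le C\sum_{n\ge0}2^{-n}a^{-nt'}<\infty. \]
So for almost every $u$ and $\mu_{F^u}$-almost every $x$, the integral $\int|x-y|^{-t'}d\mu_{F^u}(y)$ is finite, and therefore $\mu_{F^u}(B(x,r))=O(r^{t'})$. Now let $t'$ increase to $t$ along a sequence.
\end{proof}

\subsection{Alternating the windows}

\begin{proof}[Proof of Theorem~\ref{t:ifs}]
We pass from $A$ to the cocycle $L$, wait until a window has recorded that the measure is small, and restore $A$ below that window. Baire's theorem takes care of the repetition.

Let $\mathcal X$ be the $C^1$ closure of $\mathcal A$, which is a non-empty complete metric space. Consider the $F\in\mathcal U$ for which $\pi_F$ is $(s,2^{-k})$-heavy on $[\Phi(\delta),\delta]$ for some $\delta<1/k$. Let $\mathcal H_k$ be the interior of this set in $\mathcal U$ for the topology of \emph{uniform} convergence. Define $\mathcal L_k$ in the same way using $(tk/(k+1),2^{-k})$-light maps. Both sets are $C^1$ open in $\mathcal U$. By Lemmas~\ref{l:large} and~\ref{l:window} and~\eqref{e:coding}, $\mathcal L_k\cap\mathcal X$ is dense in $\mathcal X$.

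To see that $\mathcal H_k\cap\mathcal X$ is dense, take $F\in\mathcal A$ and any $\epsilon>0$ with $[F]<\eta_0-2\epsilon$. Let $L$ be given by Lemma~\ref{l:small}. By Lemma~\ref{l:franks} there is $F'\in\mathcal U$ carrying $L$, with $\|Df_i'-Df_i\|_\infty<\epsilon$. By Lemma~\ref{l:window} and~\eqref{e:coding}, $F'\in\mathcal H_k$. Since $\mathcal H_k$ is open for uniform convergence, a second application of Lemma~\ref{l:franks} gives $F''\in\mathcal H_k$ carrying $A$, with $\|Df_i''-Df_i'\|_\infty<\epsilon$. Then $F''\in\mathcal A$, and its $C^1$ distance from $F$ is $O(\epsilon)$.

We can therefore choose $F\in\mathcal X\cap\bigcap_k(\mathcal H_k\cap\mathcal L_k)$. The Borel--Cantelli lemma gives~\eqref{e:windows} for $\mu=\mu_F$, so $\ld(\mu,x)\le s$ and $\ud(\mu,x)\ge t$ almost everywhere. Since $F\in\mathcal X$, we have $Df_i=A_i$ on $K_F$ by~\eqref{e:coding}. Given $a'>a$, it follows that $\|Df_i\|\le a'$ near $K_F$, so the images of cylinders of length $n$ have diameter $O((a')^n)$. Hence $\ud(\mu,x)\le\log2/\log(1/a)=t$ for every $x\in K_F$.
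\end{proof}

Two comments on the theorem are in order.
\begin{itemize}
\item A $C^1$ IFS on the line is conformal, so by~\cite{FH} the plane cannot be replaced by $\R$. We do not address contractions of $\R$ which are differentiable but not $C^1$.
\item By~\eqref{e:windows} and the mass distribution argument of~\cite[Lemma~5.1]{Banaji}, every compact set of positive $\mu$-measure has upper $\Phi$-intermediate dimension at least $t$. On the other hand, $\mu$ is concentrated on a set of Hausdorff dimension at most $s$.
\end{itemize}

\subsection{Expanding maps and horseshoes}

A \emph{horseshoe} is a locally maximal, uniformly hyperbolic set on which the map is conjugate to the full two-sided shift on two symbols.

\begin{cor}\label{c:horseshoe}
\hfill
\begin{enumerate}[label=(\roman*)]
\item There is a $C^1$ expanding map of the $2$-torus with an invariant Bernoulli measure which is not exact dimensional.
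\item Every manifold of dimension $d\ge3$ has a $C^1$ diffeomorphism with a horseshoe whose measure of maximal entropy is not exact dimensional.
\end{enumerate}
\end{cor}

\begin{proof}
Let $F\in\mathcal U$ and $\mu$ be as in the proof of Theorem~\ref{t:ifs}.

(i) In each coordinate, the maps $g_i^{-1}|_{g_i(Q)}$ give two increasing affine maps of slope greater than $2$ on disjoint intervals. Extend these to a smooth expanding map of $\R/2\Z$ by winding sufficiently often on the complementary arcs. Take the product of the two circle maps, and replace it by $f_i^{-1}$ on $g_i(Q)$. The resulting map $T$ is $C^1$ and expanding, and $T\circ\pi_F=\pi_F\circ\sigma$. Thus $\mu$ is the required measure.

(ii) It suffices to find a compactly supported example on $\R^d=\R^2\times\R^{d-2}$. Let $J\coloneqq[0,1]^{d-2}$ and $c_i(z)\coloneqq z/4+(1/8+i/2)(1,\dotsc,1)$. By the disc theorem, there is a compactly supported smooth diffeomorphism $T_0$ which equals $g_i^{-1}\times c_i$ near $g_i(Q)\times J$ for $i=0,1$. The map $u_i\coloneqq g_i^{-1}\circ f_i-\mathrm{id}$ is supported in $Q$, and $\|Du_i\|\le1/2$. Choose smooth $\zeta_i\colon\R^{d-2}\to[0,1]$ with disjoint compact supports such that $\zeta_i=1$ near $c_i(J)$. Then
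\[ U(p,z)\coloneqq\big(p+\zeta_0(z)u_0(p)+\zeta_1(z)u_1(p),\,z\big) \]
is a compactly supported $C^1$ diffeomorphism, and $T\coloneqq U^{-1}\circ T_0$ equals $f_i^{-1}\times c_i$ near $f_i(Q)\times J$.

The maximal invariant set in these two boxes is $K_F\times K'$, where $K'$ is the attractor of $(c_0,c_1)$. It is a horseshoe with unstable space $\R^2$ and stable space $\R^{d-2}$. Its measure of maximal entropy is $\mu\times\nu$, where $\nu$ is the stationary measure of $(c_0,c_1)$. Since $\nu(B(z,r))$ is comparable to $r^{1/2}$ for $z\in K'$, the lower and upper local dimensions of $\mu\times\nu$ are those of $\mu$ increased by $1/2$.
\end{proof}

\section{The sharp regularity threshold}\label{s:sharp}

The argument above gives no control on the modulus of continuity of the derivative. If we allow the hyperbolicity to be non-uniform, then we can reach every modulus which Theorem~\ref{t:bps} does not cover.

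\begin{thm}\label{t:sharp}
Let $\omega$ be a modulus.
\begin{enumerate}[label=(\roman*)]
\item If $\omega$ is not H\"older, then there is an area-preserving $C^{1,\omega}$ diffeomorphism of $\R^2$, equal to the identity outside the unit disc, with a hyperbolic ergodic measure $\mu$ such that
\[ \ld(\mu,x)=0\quad\text{and}\quad\ud(\mu,x)\ge1\qquad\text{for $\mu$-almost every }x. \]
\item Let $\mathcal M$ be a closed manifold of dimension $d\ge2$. Then all hyperbolic ergodic measures of all $C^{1,\omega}$ diffeomorphisms of $\mathcal M$ are exact dimensional if and only if $\omega$ is H\"older.
\end{enumerate}
\end{thm}

The measure will be a limit of periodic orbits, each of which looks like a finite set on one window and is spread out like a curve on another. Each orbit is produced from an interval of homoclinic tangencies of the previous one. Perturbing such an interval by a rapidly oscillating shear is an idea of Newhouse~\cite{Newhouse}, which was iterated by Downarowicz and Newhouse~\cite{DN} in their study of entropy. The normalisation in the next definition is a resonance of the kind used by Gonchenko and Shilnikov~\cite{GS} to obtain elliptic orbits of all large periods.

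\subsection{Flat saddles}

\begin{defn}\label{d:flat}
Let $f$ be a smooth diffeomorphism of $\R^2$ with Jacobian $1$, and suppose that $T\coloneqq f^P$ fixes $p$. We call $(p,P)$ a \emph{flat saddle} if the following hold.
\begin{itemize}
\item The map $T$ is affine near $p$, with eigenvalues $\lambda>1$ and $\lambda^{-1}$.
\item There are corresponding eigenvectors $u$ and $v$, an integer $n_0$, and $T$-orbits $(z_n(x))_{n\in\Z}$, indexed by $x$ in a neighbourhood of $1$, such that
\[ z_{-n}(x)=p+x\lambda^{-n}u,\qquad z_n(x)=p+(2-x)\lambda^{-n}v\qquad\text{for }n\ge n_0. \]
\item The map $T$ is affine near each point $z_n(1)$.
\end{itemize}
The \emph{exponent} of the flat saddle is $P^{-1}\log\lambda$.
\end{defn}

The next lemma gives a model with a flat saddle of any period $q$. It is important that the bound on $G'$ does not depend on $q$.

\begin{lemma}\label{l:model}
Let $q\in\mathbb N$, $\Lambda\ge100$, $R>0$ and $\Delta\coloneqq R/q$. There is a smooth $G\colon\R\to\R$ satisfying
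\[ |G(X)-2X|\le C\Delta,\qquad|G'|\le C\Lambda,\qquad|G''|\le C\Lambda^2/\Delta, \]
where $C$ is an absolute constant, such that $h(X,Y)\coloneqq(G(X)-Y,X)$ has a flat saddle $(p_*,q)$ with exponent in $[\log(\Lambda/2),\log\Lambda]$. The first coordinates of the orbit of $p_*$ are $0,\Delta,\dotsc,(q-1)\Delta$. The $h$-orbits of $p_*$ and of the points $z_0(x)$ lie in $[-2R,2R]^2$.
\end{lemma}

\begin{proof}
The orbits of $h$ are the sequences $(X_n,X_{n-1})$ with $X_{n+1}+X_{n-1}=G(X_n)$. Let $(a_n)$ be the $q$-periodic sequence which runs through the even multiples of $\Delta$ in $[0,R)$ in increasing order, and then through the odd multiples in decreasing order. Consecutive terms differ by at most $2\Delta$, so $b_n\coloneqq a_{n+1}+a_{n-1}$ is within $4\Delta$ of $2a_n$. Let $c\coloneqq\Delta/4$, and define $\lambda_*\in[\Lambda/2,\Lambda]$ by $\lambda_*+\lambda_*^{-1}=\Lambda$. We prescribe
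\begin{align*}
G(a_n+\xi)&=b_n+\Lambda\xi&&\text{for }|\xi|\le\Delta/\Lambda\text{ and all }n,\\
G(a_0+\xi)&=b_0+(1+\lambda_*^{-1})\xi-2c&&\text{for }|\xi-c|\le\Delta/16,\\
G(a_1+\xi)&=b_1+(1+\lambda_*^{-1})\xi+2c&&\text{for }|\xi+c|\le\Delta/16.
\end{align*}
These $q+2$ intervals remain disjoint when doubled about their centres. On each doubled interval, the affine function prescribed for $G(X)-2X$ is $O(\Delta)$. Multiply it by a rescaled bump function which equals $1$ on the interval and is supported in its double. Summing and adding $2X$ gives a function $G$ with the stated bounds.

The point $p_*\coloneqq(a_0,a_{-1})$ has period $q$. Near its orbit, $h$ is affine with a fixed linear part, which has eigenvalues $\lambda_*^{\pm1}$ and eigenvectors $(1,\lambda_*^{\mp1})$. For $|x-1|<1/4$ put
\[ \xi_n\coloneqq cx\lambda_*^n\quad(n\le0),\qquad\xi_n\coloneqq-c(2-x)\lambda_*^{1-n}\quad(n\ge1). \]
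If $n\notin\{0,1\}$ then $|\xi_n|<\Delta/\Lambda$ and $\xi_{n+1}+\xi_{n-1}=\Lambda\xi_n$. Moreover, $|\xi_0-c|=|\xi_1+c|<\Delta/16$, and
\[ \xi_1+\xi_{-1}=(1+\lambda_*^{-1})\xi_0-2c,\qquad\xi_2+\xi_0=(1+\lambda_*^{-1})\xi_1+2c. \]
So $X_n\coloneqq a_n+\xi_n$ defines an orbit in $[-2R,2R]^2$, and $h$ is affine near each of its points. Definition~\ref{d:flat} holds with $z_n(x)\coloneqq(X_{nq},X_{nq-1})$, $\lambda\coloneqq\lambda_*^q$, $u\coloneqq c(1,\lambda_*^{-1})$ and $v\coloneqq-c\lambda_*(1,\lambda_*)$.
\end{proof}

\subsection{The inductive step}

Let $\mathcal D$ be the group of smooth area-preserving diffeomorphisms of $\R^2$ with compact support in the open unit disc. To compare different periodic orbits, we now take $\Omega$ to be the group of profinite integers $\varprojlim\Z/n\Z$, with Haar measure $\PP$. The translation $w\mapsto w+1$ is ergodic, and the residue of $w$ modulo any $P$ is uniformly distributed. The \emph{orbit map} of a flat saddle $(p,P)$ of $f$ is $\pi(w)\coloneqq f^{w\bmod P}(p)$.

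\begin{prop}\label{p:step}
Suppose that $\omega$ is not H\"older. Let $f\in\mathcal D$ have a flat saddle with exponent $\chi$ and orbit map $\pi$, and let $\epsilon\in(0,1)$. Then there is $\tilde f\in\mathcal D$ with a flat saddle whose exponent $\tilde\chi$ and orbit map $\tilde\pi$ satisfy:
\begin{enumerate}[label=(\roman*)]
\item $\|\tilde f-f\|_{1,\omega}<\epsilon$;
\item $\tilde\chi>\chi-\epsilon$, and $\tilde\pi$ is $\epsilon$-close to $\pi$;
\item for some $\delta,\delta'\in(0,\epsilon)$, the map $\tilde\pi$ is strongly $(\epsilon,\epsilon)$-heavy on $[\delta^{1/\epsilon},\delta]$ and strongly $(1-\epsilon,\epsilon)$-light on $[(\delta')^{1/\epsilon},\delta']$.
\end{enumerate}
\end{prop}

\begin{proof}
An orbit which spends $k$ periods near the saddle magnifies a shear at the tangency by $\lambda^k$. An exponentially small shear therefore turns the return map into the model of Lemma~\ref{l:model}, with almost no loss in the exponent.

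\textbf{Step 1}: Coordinates. Use the notation of Definition~\ref{d:flat}. For large $n$, take affine coordinates with origin $p$ and basis $\lambda^{-n}u,\lambda^{-n}v$, and put $m\coloneqq2n$ and $z\coloneqq(1,0)$. Then $T(x,y)=(\lambda x,y/\lambda)$ on $[-2,2]^2$. Near $z$, the map $T^m$ is affine with determinant $1$ and sends $(x,0)$ to $(0,2-x)$. Hence for some $\gamma\in\R$,
\begin{equation}\label{e:transition}
T^m(x,y)=(y,\,2-x+\gamma y)\qquad\text{near }z.
\end{equation}
We have $T^l(z)\to p\ne z$ as $l\to\pm\infty$, so $z$ is not periodic. The set $Z$ consisting of the $f$-orbit of $p$ and the points $f^l(z)$ with $l\ne0$ is therefore compact and does not contain $z$. Fix a closed disc $W$ centred at $z$ which lies in the open unit disc and misses $Z$. Fix also a smooth function $\beta$, supported in $W$, which equals $1$ near $z$.

\textbf{Step 2}: The perturbation. Fix $\eta\in(0,1)$ with $\eta\chi<\epsilon$, and let $M\coloneqq3/\epsilon^2$. From now on $k$ is a large integer, and $C$ denotes constants which do not depend on $k$. Take $G$, $h$ and $p_*$ from Lemma~\ref{l:model} with
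\[ R\coloneqq\lambda^{-k},\qquad\Lambda\coloneqq\lambda^{(1-\eta)k},\qquad q\coloneqq\lceil\lambda^{Mk}\rceil, \]
and let $\phi(x)\coloneqq\lambda^{-k}(G(x-1)-\gamma\lambda^{-k}x)$. On $W$ we have
\[ |\phi|\le C\lambda^{-k},\qquad|\phi'|\le C\lambda^{-\eta k},\qquad|\phi''|\le C\lambda^{(M+2)k}. \]
Let $H(x,y)\coloneqq\beta(x,y)\int_1^x\phi$, and let $S\in\mathcal D$ be the time-one map of the vector field $(-\partial_yH,\partial_xH)$. Then $S$ is the identity outside $W$, and $S(x,y)=(x,y+\phi(x))$ on a neighbourhood of $z$ which does not depend on $k$. Put $\tilde f\coloneqq f\circ S$. The vector field has $C^1$ norm at most $C\lambda^{-\eta k}$ and $C^2$ norm at most $C\lambda^{(M+2)k}$. By Gr\"onwall's inequality and the chain rule,
\[ \|\tilde f-f\|_{C^1}\le C\lambda^{-\eta k},\qquad\|D^2(\tilde f-f)\|_\infty\le C\lambda^{(M+2)k}. \]
Apply Lemma~\ref{l:cost} with $\delta_k=\lambda^{-\eta k}$ and $\theta=\eta/(M+3)$. It shows that (i) holds for infinitely many $k$. It is now enough to prove the other assertions for all large $k$.

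\textbf{Step 3}: The return map. Define an invertible affine map by
\[ \Theta(X,Y)\coloneqq\big(1+X,\;\lambda^{-k}(1-Y+\gamma\lambda^{-k}(1+X))\big). \]
Let $(X,Y)\in[-3R,3R]^2$ and $X'\coloneqq G(X)-Y$, so that $|X'|\le CR$. Then
\[ \hat z\coloneqq S(\Theta(X,Y))=\big(1+X,\;\lambda^{-k}(1+X')\big), \]
and by~\eqref{e:transition}, for $0\le i\le k$,
\begin{equation}\label{e:passage}
T^{m+i}(\hat z)=\big(\lambda^{i-k}(1+X'),\;\lambda^{-i}(1-X+\gamma\lambda^{-k}(1+X'))\big).
\end{equation}
In particular $T^{m+k}(\hat z)=\Theta(X',X)$. Let $N\coloneqq(m+k)P$. The point $\hat z$ is within $CR$ of $z$. The point~\eqref{e:passage} is within $C\lambda^{-k/2}$ of $T^{m+i}(z)$ if $i\le k/2$, and of $T^{i-k}(z)$ otherwise. Consequently, for $0<l<N$ the point $f^l(\hat z)$ is within $C\lambda^{-k/2}$ of $f^l(z)$ or $f^{l-N}(z)$. Both of these belong to $Z$, so $f^l(\hat z)\notin W$. The shear therefore acts only at the first of the $N$ steps, and
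\[ \tilde f^N\circ\Theta=\Theta\circ h\qquad\text{on }[-3R,3R]^2. \]
It follows that $(\tilde p,qN)$ is a flat saddle of $\tilde f$, where $\tilde p\coloneqq\Theta(p_*)$. Its exponent is at least $N^{-1}\log(\Lambda/2)$, which tends to $(1-\eta)\chi>\chi-\epsilon$.

Suppose that $l\equiv(m+i)P+j$ modulo $N$, where $0\le i<k$ and $0\le j<P$. Then $f^l(p)=f^j(p)$, so~\eqref{e:passage} gives
\[ |\tilde f^l(\tilde p)-f^l(p)|\le C(\lambda^{-i}+\lambda^{i-k}). \]
Thus the left-hand side exceeds $\epsilon$ for at most $C$ of the $N$ residue classes. This proves (ii).

\textbf{Step 4}: The two windows. Let $\tilde\mu\coloneqq\tilde\pi_*\PP$. Divide the orbit of $\tilde p$ into the $N$ clusters
\[ \{\,\tilde f^l(\Theta(h^j(p_*))):0\le j<q\,\},\qquad0\le l<N. \]
By the formulae in Step~3, each cluster has diameter at most $C\lambda^{-k}$. Put $\delta\coloneqq\lambda^{-\epsilon k/2}$. If $x$ lies on the orbit and $\delta^{1/\epsilon}\le r\le\delta$, then $B(x,r/2)$ contains a whole cluster. Since $N$ grows linearly in $k$,
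\[ \tilde\mu(B(x,r/2))\ge1/N\ge2\delta^\epsilon\ge2r^\epsilon. \]

For the second window, note that $\Theta(X,Y)$ and $S(\Theta(X,Y))$ both have first coordinate $1+X$. On the latter points, $f^l$ with $l<N$ is a composition of at most $(m+1)P$ iterates of $f$ and one map $\operatorname{diag}(\lambda^i,\lambda^{-i})$ with $0\le i<k$. So two points of a cluster whose values of $X$ differ by $j\Delta$ are at distance at least $C^{-1}\lambda^{-k}j\Delta$. A ball of radius $2r$ therefore contains at most $1+C\lambda^kr/\Delta$ points of each cluster, and
\[ \tilde\mu(B(x,2r))\le q^{-1}+C\lambda^{2k}r. \]
Put $\delta'\coloneqq\lambda^{-3k/\epsilon}$, so that $(\delta')^{1/\epsilon}=\lambda^{-Mk}\ge q^{-1}$. If $(\delta')^{1/\epsilon}\le r\le\delta'$, then
\[ \tilde\mu(B(x,2r))\le C\lambda^{2k}r\le C\lambda^{-k}r^{1-\epsilon}\le r^{1-\epsilon}/2. \]
This proves (iii).
\end{proof}

\subsection{Passing to the limit}

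\begin{proof}[Proof of Theorem~\ref{t:sharp}]
(i) Take $h$ from Lemma~\ref{l:model} with $q=1$, $\Lambda=100$ and $R$ small. It is a quarter turn followed by the shear $(x,y)\mapsto(x+G(y),y)$, and both are time-one maps of Hamiltonian flows. Cutting off the Hamiltonians outside $B(0,1/2)$ gives $f_0\in\mathcal D$ which equals $h$ on $[-3R,3R]^2$. So $f_0$ has a flat saddle, with exponent $\chi_0>0$ and orbit map $\pi_0$.

Apply Proposition~\ref{p:step} repeatedly, with parameters $\epsilon_j\le2^{-j}$, to obtain $f_j$, $\chi_j$ and $\pi_j$ for $j\ge1$. After step $j$, Lemma~\ref{l:window}~(ii) gives $\rho_j>0$ such that every map which is $\rho_j$-close to $\pi_j$ is $(\epsilon_j,\epsilon_j)$-heavy on one window in $(0,\epsilon_j)$ and $(1-\epsilon_j,\epsilon_j)$-light on another. We choose the parameters successively so that $\sum_{i>j}\epsilon_i\le\rho_j$ for all $j\ge0$. Here $\rho_0\in(0,\chi_0/2)$ is so small that $\|f-f_0\|_{C^1}\le\rho_0$ implies $\|D(f_0^{-1}\circ f-\mathrm{id})\|_\infty\le1/2$.

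The maps $f_j$ converge in $\|\cdot\|_{1,\omega}$ to a map $f$, which is a diffeomorphism by the choice of $\rho_0$. It preserves area and is the identity outside the unit disc. By the Borel--Cantelli lemma, the maps $\pi_j$ converge almost everywhere to a map $\pi$, which is $\rho_j$-close to $\pi_j$ for every $j$. Let $\mu\coloneqq\pi_*\PP$. Applying the Borel--Cantelli lemma to the two sequences of windows shows that $\ld(\mu,x)=0$ and $\ud(\mu,x)\ge1$ almost everywhere.

Since $f_j(\pi_j(w))=\pi_j(w+1)$, we have $f(\pi(w))=\pi(w+1)$ almost everywhere. Hence $\mu$ is invariant and ergodic. The measures $\mu_j\coloneqq(\pi_j)_*\PP$ converge weakly to $\mu$, so by~\eqref{e:exponent}, for every $n$,
\[ \frac1n\int\log\|Df^n\|\,d\mu=\lim_{j\to\infty}\frac1n\int\log\|Df_j^n\|\,d\mu_j\ge\inf_j\chi_j\ge\frac{\chi_0}2. \]
Thus $\chi(f,\mu)>0$. The two exponents sum to zero because $f$ preserves area, so $\mu$ is hyperbolic.

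(ii) If $\omega$ is H\"older then Theorem~\ref{t:bps} applies. Otherwise, it suffices to find a compactly supported counterexample on $\R^d$ and place it in a chart. For $d=2$ this is (i), so let $d\ge3$. Put $u\coloneqq f_0^{-1}\circ f-\mathrm{id}$, and let $\zeta\colon\R^{d-2}\to[0,1]$ be a smooth bump function which equals $1$ near $0$. Since $\|Du\|\le1/2$, the map $U(p,z)\coloneqq(p+\zeta(z)u(p),z)$ is a compactly supported $C^{1,\omega}$ diffeomorphism. By the disc theorem, there is a compactly supported smooth diffeomorphism $T_0$ with $T_0(p,z)=(f_0(p),z/2)$ on $B(0,2)$. Then $T_0\circ U$ equals $(p,z)\mapsto(f(p),z/2)$ near $\operatorname{supp}(\mu)\times\{0\}$. The copy of $\mu$ on $\R^2\times\{0\}$ is ergodic and hyperbolic for this map, and has the same local dimensions as $\mu$.
\end{proof}

We finish with two remarks on the scope of the results.
\begin{itemize}
\item The measure in (i) is a factor of a group rotation, so its entropy is zero. For $d\ge4$, one can replace $z\mapsto z/2$ by a smooth orientation-preserving diffeomorphism with a horseshoe, and take the product of $\mu$ with its measure of maximal entropy. This gives ergodic examples of positive entropy for every modulus which is not H\"older.
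\item We have not determined which moduli force exact dimensionality for stationary measures of planar IFSs. Theorem~\ref{t:ifs} shows that some condition beyond continuity of the derivative is needed, but it may be weaker than the H\"older condition.
\end{itemize}

\end{document}
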